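\documentclass[]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{construction}[lemma]{Construction}

\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Spin}{\mathbf{Spin}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Esc}{\mathsf{E}_7^{\mathrm{sc}}}
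\newcommand{\Ead}{\mathsf{E}_7^{\mathrm{ad}}}

\title[Essential dimension in characteristic two]{Hermitian cubic norm structures and essential dimension in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The split simply connected group of type $\mathsf{E}_7$ is known to have essential dimension $11$ in characteristic zero. We prove the upper bound $11$ over every field, with one step using hermitian cubic norm structures with one generator, and we prove the matching lower bound in characteristic $2$.

In characteristic $2$ ramification is wild, so we work with derivations of square zero instead of inertia groups, and we exclude them using an anisotropic quartic norm. The same method shows that, in characteristic $2$, the essential $2$-dimension is $27$ for the adjoint group of type $\mathsf{E}_7$ and $72$ for the group of type $\mathsf{E}_8$.
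\end{abstract}

\maketitle

\section{Introduction}

Essential dimension goes back to Buhler and Reichstein \cite{BR97,Rei00}. The number $\ed(\bG)$ counts the parameters needed to define a torsor under an algebraic group $\bG$, and $\ed(\bG;2)$ counts them up to field extensions of odd degree. Computing these numbers for the exceptional groups is a long-standing problem, see \cite{Mer13}. For the split simply connected group $\Esc$, and away from small characteristics, the lower bound $7$ is in \cite{RY00,GR09}, while the upper bound was lowered to $29$ in \cite{Mac13} and to $11$ by L\"otscher and MacDonald \cite[Theorem 7.9]{LM17}. Ofek \cite{Ofe24} improved the lower bounds for several groups by valuation theory. The recent preprint \cite[Section 9]{EpD26} reaches $\ed(\Esc;2)=11$, and also treats the adjoint group $\Ead$, in characteristic different from $2$.

Much less is known in characteristic $2$. The usual valuation arguments follow the inertia group of a torsor down to a field of definition. In characteristic $2$, however, a tame torsor can descend to a wild one. Spin groups were handled by Totaro \cite{Tot19}, and type $\mathsf{A}$ in bad characteristic is studied by Baek \cite{Bae26}. For the largest exceptional groups, the best bounds we know of in characteristic $2$ are those of \cite{BC15,GG16}:
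\[ \ed(\Esc)\le 49,\qquad 8\le \ed(\Ead;2)\le 118,\qquad 9\le \ed(\mathsf{E}_8;2)\le 231. \]
We prove the following for the split groups over a field $k$ (Theorem \ref{thm: main}).
\begin{enumerate}
\item For every $k$, one has $\ed(\Esc)\le 11$.
\item If $k$ has characteristic $2$, then
\begin{itemize}
\item $\ed(\Esc)=\ed(\Esc;2)=11$,
\item $\ed(\Ead;2)=27$,
\item $\ed(\mathsf{E}_8;2)=72$.
\end{itemize}
\end{enumerate}
Together with \cite{EpD26}, this gives $\ed(\Esc)=11$ over every field. We do not determine the absolute essential dimensions of $\Ead$ and $\mathsf{E}_8$.

Smet \cite{Sme25} showed that, in any characteristic, a hermitian cubic norm structure with one generator $v$ is spanned by $v$, $v^\sharp$ and $v\times v^\sharp$, and questions about the quartic norm can be decided on these small structures. The corresponding structurable algebras are $8$-dimensional subspaces of the $56$-dimensional representation of $\Esc$, and such subspaces appear twice below. Two general vectors determine one such subspace, which gives the upper bound; we use Smet's spanning set in one step of Lemma \ref{lem: birational}. The whole representation is a sum of seven of them, and for the lower bound we twist it so that the quartic norm is anisotropic on each.

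The main new step is the following. A torsor that depends on too few parameters carries an invariant derivation of square zero. The leading term of this derivation still has square zero, however wild the field of definition is. For our torsors no such leading term exists.

Several other ingredients are borrowed. The subgroup of type $3\mathsf{A}_1+\mathsf{D}_4$ is the one used in \cite{LM17}, and it is applied to $\Ead$ in \cite{EpD26}. The binary code attached to $7\mathsf{A}_1$ and the count $4\cdot 8=32$ also occur in \cite[Section 9]{EpD26}. Our torsors imitate the loop torsors of \cite{GR09,Ofe24}. Finally, we use the results of Karpenko and Merkurjev \cite{KM08} on Severi--Brauer varieties in the spirit of \cite{BRV10}.

\subsection{Outline}

Section 2 relates structures with one generator to $\Esc$ and proves the upper bound $11$.

Section 3 contains the general argument for lower bounds in characteristic $2$.

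In Section 4 we apply it to the three groups.

The computations of generic stabilizers are collected in Appendix \ref{app}.

\section{Structures with one generator and the group $\mathsf{E}_7$}

In this section $k$ is an arbitrary field and $\bG=\Esc$.

\subsection{Basic constructions}

\begin{definition}
Let $\bH$ be a smooth affine $k$-group and $Q$ an $\bH$-torsor over a field $L\supset k$. Then $\ed(Q)$ is the least transcendence degree over $k$ of an intermediate field to which $Q$ descends, and $\ed(Q;2)$ is the least value of $\ed(Q_{L'})$ for $L'/L$ of odd degree. The suprema over all $L$ and $Q$ are $\ed(\bH)$ and $\ed(\bH;2)$.

A representation $W$ of $\bH$ is \textit{generically free} if the scheme-theoretic stabilizers are trivial on a dense open subset.
\end{definition}

We use some standard facts, see \cite{BF03,Mer13}. One has $\ed(\bH;2)\le\ed(\bH)$, and neither number grows when $k$ is enlarged. If $W$ is generically free, then a dense open subset of $W$ is an $\bH$-torsor and
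\begin{equation}\label{eq: free bound}
\ed(\bH)\le \dim W-\dim\bH .
\end{equation}

\begin{construction}
Let $\mathbb{A}$ be the split Albert algebra, with norm $N$, adjoint $\sharp$ and trace form $T$. Let $K=k\times k$ with the exchange involution. The $K$-module $J=\mathbb{A}\times\mathbb{A}$ is a hermitian cubic norm structure for
\begin{gather*}
N(a,b)=(N(a),N(b)),\qquad (a,b)^\sharp=(b^\sharp,a^\sharp),\\
T((a,b),(c,d))=(T(a,d),T(b,c)).
\end{gather*}
As usual, $\times$ is the linearisation of $\sharp$. The structurable algebra $A=K\oplus J$ carries the \textit{quartic norm}
\begin{equation}\label{eq: quartic}
q(\kappa,v)=(\kappa\bar\kappa-T(v,v))^2+4\kappa N(v)+4\bar\kappa\overline{N(v)}-4T(v^\sharp,v^\sharp).
\end{equation}
In the notation of \cite[Section 3.1]{Sme25}, this is $q(x)=\nu(\sqrt2x,x\bar x)$.

The space $A$ is the faithful minuscule representation of $\bG$, and $q$ is invariant. This is Freudenthal's model, which is defined over $\mathbb{Z}$, see \cite{Bro69,GPR23}. There is a Levi subgroup $\bL=\mathsf{E}_6\cdot\Gm$ preserving $K$ and $J$. Its subgroup $\mathsf{E}_6$ fixes $K$ pointwise and acts on $J$ by automorphisms, while the central $\Gm$ acts on $J$ through units of $K$.

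Let $J_0\subset J$ consist of the pairs of diagonal matrices and put $A_0=K\oplus J_0$. This is the fixed space of the usual subgroup $\Spin_8\subset\mathsf{E}_6$.
\end{construction}

\begin{construction}\label{con: fano}
We use the description of $\mathsf{E}_7$ by the Fano plane, see \cite{Man06}. Let $\bT\subset \bL$ be the diagonal maximal torus. Take orthogonal vectors $\epsilon_u$ of equal length, indexed by the seven points $u$. With $\ell$ running over the seven lines,
\begin{itemize}
\item the roots of $\bG$ are the $\pm2\epsilon_u$ and the $\sum_{u\notin\ell}\pm\epsilon_u$,
\item the weights of $A$ are the $\sum_{u\in\ell}\pm\epsilon_u$.
\end{itemize}
Since $A$ is minuscule, it has a basis of weight vectors $a_\mu$ on which the root vectors act by $e_\alpha a_\mu=\pm a_{\mu+\alpha}$ if $\mu+\alpha$ is a weight, and by zero otherwise.

The roots $\pm2\epsilon_u$ define subgroups $\SL(V_u)$ with $\dim V_u=2$, and
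\[ A=\bigoplus_\ell A_\ell,\qquad A_\ell=\bigotimes_{u\in\ell}V_u .\]
All subsystems of type $\mathsf{D}_4$ are conjugate. So we may assume that $A_0=A_{\ell_0}$ for a line $\ell_0=\{1,2,3\}$, and that $K$ has the weights $\pm\omega$ with $\omega=\epsilon_1+\epsilon_2+\epsilon_3$.

Let $\bN$ be the reduced stabilizer of $A_0$, formed over the prime field. It contains $\bT$, so $\bN^\circ$ is generated by $\bT$ and the root groups that preserve $A_0$. Hence $\bN^\circ$ is the image of $\SL(V_1)\times\SL(V_2)\times\SL(V_3)\times\Spin_8$ and has dimension $37$. Writing $O_1,O_2,O_3$ for the three $8$-dimensional representations of $\Spin_8$, we have
\[ A=A_0\oplus A',\qquad A'=\bigoplus_{i=1}^3V_i\otimes O_i. \]
An element of the Weyl group which preserves a basis of the root system of $\bN^\circ$ and each summand of $A'$ is trivial. The collineations fixing $\ell_0$ realize all permutations of these summands. So $\bN/\bN^\circ\cong S_3$.
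\end{construction}

\subsection{The upper bound}

For $v\in J$, write $\langle v\rangle$ for the $K$-span of $v$, $v^\sharp$ and $v\times v^\sharp$. By \cite[Section 2.2]{Sme25}, this is the substructure generated by $v$. Clearly $g\langle v\rangle=\langle gv\rangle$ for $g\in\bL$, and $\langle v\rangle\subset J_0$ for $v\in J_0$.

\begin{lemma}\label{lem: generator}
Let $v=(a,b)\in J_0$, with diagonal entries $a_i$ and $b_i$. If the three products $c_i=a_ib_i$ are distinct, then $\langle v\rangle=J_0$.
\begin{proof}
The first components of $v$, $v^\sharp$ and $v\times v^\sharp$ are $a$, $b^\sharp$ and $b\times a^\sharp$. They are the columns of the matrix whose $i$-th row is $(a_i,\ b_jb_l,\ a_i(c_j+c_l))$, where $\{i,j,l\}=\{1,2,3\}$. Its determinant is $\pm\prod_{i<j}(c_i-c_j)$. The second components are symmetric to the first.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem: birational}
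The action map $\bG\times^{\bN}(A_0\times A_0)\longrightarrow A\times A$ is birational.
\begin{proof}
We may assume that $k$ is algebraically closed. Both sides are smooth and irreducible of dimension $112$.

First, we show that the map is generically \'etale. This asks that
\[ \fg/\mathfrak{n}\longrightarrow (A/A_0)^2,\qquad e\mapsto (ex,ey), \]
be bijective for general $x,y\in A_0$, where $\mathfrak n$ is the Lie algebra of $\bN$. This map is a direct sum of $24$ blocks, one for each weight $\lambda$ of each $O_i$. The source of a block is spanned by the four root vectors $e_{\lambda+\delta}$ with $\delta=\pm\epsilon_j\pm\epsilon_l$. Its target consists of two copies of the span of the $a_{\lambda\pm\epsilon_i}$. The coefficient of $a_{\lambda\pm\epsilon_i}$ in $e_{\lambda+\delta}x$ is, up to sign, the coefficient of $a_{-\delta\pm\epsilon_i}$ in $x$. So the entries of the $4\times4$ block are, up to sign, the $16$ coordinates of $(x,y)$, and its determinant is a nonzero polynomial.

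It remains to prove injectivity on a dense set. Take $x\in K^\times$. The root vectors outside $\bL$ send $x$ to a basis of $J$, and the $e_{\pm2\epsilon_i}$ with $i\in\ell_0$ send it to a basis of $J_0$. The second fact shows that $\bN K^\times$ is dense in $A_0$. The first fact, together with the curve $\bT x\subset K$, shows that $\dim\bG x\ge55$. Hence $\mathsf{E}_6$ is the reduced identity component of the stabilizer of $x$.

Let $\Omega$ be the set of pairs $(x,(\kappa,v))\in K^\times\times A_0$ with $\langle v\rangle=J_0$. By Lemma \ref{lem: generator}, the constructible set $\bN\Omega$ is dense in $A_0\times A_0$. It suffices to show that any $g\in\bG(k)$ which carries a pair $(x,(\kappa,v))\in\Omega$ into $\Omega$ lies in $\bN$.

Such a $g$ normalizes $\mathsf{E}_6$, so it centralizes or inverts the central torus of $\bL$. The group $\bN$ contains a Weyl element sending $\omega$ to $-\omega$, and this element inverts the torus. After multiplying $g$ on the left by it if necessary, we have $g\in\bL$ and still $gv\in J_0$. Then $gK=K$ and $gJ_0=\langle gv\rangle\subset J_0$, so $g\in\bN$.
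\end{proof}
\end{lemma}

\begin{proposition}\label{prop: upper 11}
Over every field, $\ed(\Esc)\le 11$.
\begin{proof}
Lemma \ref{lem: birational} gives a $\bG$-equivariant rational map $A\times A\dashrightarrow\bG/\bN$. Twist it by a $\bG$-torsor over an infinite field. The source remains a vector space, so the target has a rational point, and the torsor comes from $\bN$. Over a finite field every $\bG$-torsor is trivial. Hence $\ed(\bG)\le\ed(\bN)$. By Lemma \ref{lem: app N}, the $\bN$-module $A'$ is generically free, and \eqref{eq: free bound} gives $\ed(\bN)\le48-37$.
\end{proof}
\end{proposition}

\subsection{The quartic norm in characteristic two}

Suppose that $k$ has characteristic $2$. By \eqref{eq: quartic}, we have $q=q_0^2$ for the quadratic form $q_0(\kappa,v)=\kappa\bar\kappa-T(v,v)$, which is therefore invariant as well. It is nonzero on $K$. Since the Weyl group is transitive on the weights, it is nonzero on every $A_\ell$.

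\begin{lemma}\label{lem: square zero isotropic}
Let $\ell$ and $\ell'$ be lines, and work over any commutative $k$-algebra. Let $x$ be a linear combination of the root vectors for the roots $\sum_{u\notin\ell'}\pm\epsilon_u$, and suppose that $x^{[2]}=0$. Then $q_0(xv)=0$ for all $v\in A_\ell$.
\begin{proof}
Choose $u\in\ell\cap\ell'$. Write $v=v_++v_-$, where $v_\pm$ has weight $\pm1$ for the diagonal torus of $\SL(V_u)$. This torus centralizes $x$, so $xv_\pm$ has weight $\pm1$ and $q_0(xv_\pm)=0$. Using the invariance of the polar form, we get
\[ q_0(xv)=q_0(xv_+,xv_-)=q_0(v_+,x^{[2]}v_-)=0. \qedhere \]
\end{proof}
\end{lemma}

\section{Torsors and derivations of square zero}

In this section $k$ is algebraically closed of characteristic $2$, and $\bG$ is any semisimple group with Lie algebra $\fg$. We construct a graded torsor from a suitable subgroup of $\bG$. We then show what it must contain if $\ed(\bG;2)$ is small.

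\subsection{A graded torsor}

\begin{definition}\label{def: admissible}
Let $\bM\subset\bG$ be a connected semisimple subgroup with center $\bC\cong\mu_2^r$, and let $\fg=\bigoplus\fg_\chi$ be the decomposition under the characters $\chi\in\widehat\bC$. Fix a power $d>1$ of $2$. An $\bM$-module is \textit{small} if it has dimension $d$ and $\bC$ acts on it by a single nontrivial character.

Let $W=W_1\oplus\dots\oplus W_r$ be a sum of small modules. We call $(\bM,W)$ \textit{admissible} if
\begin{enumerate}
\item \label{ad1} $\fg_0$ is the Lie algebra of $\bM$,
\item \label{ad2} $d$ divides the dimension of every $\bM$-module on which $\bC$ acts by a single nontrivial character,
\item \label{ad3} the characters of the $W_i$ form a basis of $\widehat\bC$, and each $W_i$ carries a nonzero invariant quadratic form $t_i$,
\item \label{ad4} $W$ is generically free.
\end{enumerate}
\end{definition}

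For the rest of the section, fix an admissible pair and put
\[ n=\dim W-\dim\bM,\qquad X=\mathbb{P}(W_1)\times\dots\times\mathbb{P}(W_r). \]

\begin{construction}\label{con: torsor}
Let $\Gm^r$ scale the summands of $W$ and put $\widetilde\bM=\bM\cdot\Gm^r\subset\mathbf{GL}(W)$. We have $\bM\cap\Gm^r=\bC=\mu_2^r$. An element of $\widetilde\bM$ that fixes a general vector preserves every $t_i$, so it lies in $\bM$. Thus $W$ is generically free for $\widetilde\bM$.

Let $\widetilde P$ be the generic fibre of the quotient of $W$ by $\widetilde\bM$. It is an $\widetilde\bM$-torsor over the field $F=k(X)^{\bM}$, which has transcendence degree $n-r$. The functions $t_i$ make $\widetilde P$ an $\bM$-torsor over $F[t_1^{\pm1},\dots,t_r^{\pm1}]$.

Let $F'$ be the fixed field of a Sylow $2$-subgroup of the absolute Galois group of $F$. For an odd integer $m$, put
\[ S=F'[s_1^{\pm1},\dots,s_r^{\pm1}],\qquad s_i^m=t_i, \]
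and let $P=\Spec\Lambda$ be the $\bM$-torsor over $S$ obtained from $\widetilde P$ by base change.

The action of $\Gm^r$ grades the functions on $\widetilde P$ by $\mathbb{Z}^r$. Setting $\deg s_i=\frac1m\deg t_i$, we get a grading of $\Lambda$ by $\Gamma=\frac1m\mathbb{Z}^r$. Since $m$ is odd, $\Gamma/2\Gamma=\mathbb{Z}^r/2\mathbb{Z}^r=\widehat\bC$, and $\bC$ acts on $\Lambda_\gamma$ by the class of $\gamma$.

Let $\Lambda'\supset\Lambda$ be obtained by inverting all nonzero homogeneous elements. Put $\Phi=k(X)\otimes_FF'$. This is a field, because $\widetilde P$ is geometrically integral, and it is a union of extensions of $k(X)$ of odd degree. If $z_i$ is a nonzero linear form on $W_i$, then $\Lambda'$ is free over $\Phi[z_1^{\pm1},\dots,z_r^{\pm1}]$ on the monomials in the $s_i$ with exponents in $\{0,\dots,m-1\}$. Hence $\Lambda'_0=\Phi$, and every $\Lambda'_\gamma$ with $\gamma\in\Gamma$ is one-dimensional over $\Phi$.

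For an $\bM$-module $U$, the twist $U_P=(\Lambda\otimes U)^{\bM}$ is a graded free $S$-module of rank $\dim U$. The coordinates of a nonzero homogeneous $f\in U_P$ have their ratios in $\Phi$, so they define a point $[f]\in\mathbb{P}(U)(\Phi)$.
\end{construction}

The next lemma relies on two known results, both valid in every characteristic.
\begin{itemize}
\item[(a)] There is an $\bM/\bC$-torsor over some field $k_0\supset k$ with the following property. For each $\chi\in\widehat\bC$, the index of the associated Brauer class is the greatest common divisor of the dimensions of the $\bM$-modules on which $\bC$ acts by $\chi$. See \cite{Mer96} and \cite[Section 4]{KM08}.
\item[(b)] Consider a finite $2$-torsion subgroup of a Brauer group, and a basis of it for which the sum of the indices is minimal. Let $B$ be the product of the Severi--Brauer varieties of the corresponding division algebras. Then every cycle of dimension $\dim B$ on $B\times B$ has degrees of the same parity over the two factors. See \cite[Section 2]{KM08}.
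\end{itemize}

\begin{lemma}\label{lem: generic}
Let $U_1,\dots,U_r$ be small modules whose characters form a basis of $\widehat\bC$, and let $f_i\in(U_i)_P$ be nonzero and homogeneous. Then $([f_1],\dots,[f_r])$ maps $\Spec\Phi$ to the generic point of $Y=\prod\mathbb{P}(U_i)$, and $\Phi/k(Y)$ is separable algebraic.

In particular, if $U$ is any small module and $f\in U_P$ is nonzero and homogeneous, then no nonzero homogeneous polynomial on $U$ vanishes at $f$.
\begin{proof}
Let $\Sigma\subset X\times Y$ be the closure of the image of $\Spec\Phi$. It is $\bM$-stable and $k(X)\subset k(\Sigma)\subset\Phi$, so $\Sigma$ has odd degree over $X$.

Twist $X$, $Y$ and $\Sigma$ by the torsor in (a). This does not change degrees. By condition (\ref{ad2}), every nontrivial character gives a Brauer class of index at least $d$. So $\widehat\bC$ embeds in the Brauer group of $k_0$, and the twisted $X$ and $Y$ are the products of Severi--Brauer varieties for two minimal bases of it.

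In particular, there is a rational map from the twisted $Y$ to the twisted $X$. Compose its graph with $\Sigma$ as a correspondence. Degrees over either factor multiply under composition, so the composite has odd degree over the first factor. By (b) it has odd degree over the second. Hence $\Sigma$ has odd degree over $Y$. So $\Phi$ is a union of extensions of $k(Y)$ of odd degree, and these are separable.

For the last claim, complete $U$ by suitable $W_i$ to a family as above, and choose the other $f_i$ arbitrarily.
\end{proof}
\end{lemma}

\subsection{The Atiyah algebra}

\begin{definition}
For an $\bH$-torsor $Q$ over a $k$-algebra $R$, let $\At(Q)$ be the $R$-module of $\bH$-invariant derivations of the coordinate ring of $Q$. It is closed under brackets and under $D\mapsto D^2$. It fits in the Atiyah sequence
\[ 0\longrightarrow \mathfrak{h}_Q\longrightarrow\At(Q)\longrightarrow\Der(R)\longrightarrow0, \]
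where $\mathfrak{h}_Q$ is the twisted Lie algebra of $\bH$. On $\mathfrak{h}_Q$, squaring is the map $x\mapsto x^{[2]}$.
\end{definition}

Let $Q=P\times^{\bM}\bG$. The natural map $\At(P)\to\At(Q)$ is injective and respects squares. Comparing the two Atiyah sequences and using condition (\ref{ad1}), we obtain a decomposition of graded free $S$-modules
\begin{equation}\label{eq: decomposition}
\At(Q)=\At(P)\oplus\bigoplus_{\chi\ne0}(\fg_\chi)_P .
\end{equation}
Elements of $\At(P)$ commute with $\bC$, so their degrees lie in $2\Gamma$. The degrees in $(\fg_\chi)_P$ lie in the class $\chi$ of $\Gamma/2\Gamma$. Hence every homogeneous element of $\At(Q)$ lies in a single summand of \eqref{eq: decomposition}.

\begin{lemma}\label{lem: M rigid}
If $D\in\At(P)$ is homogeneous and $D^2=0$, then $D=0$.
\begin{proof}
The derivation $D$ acts coordinatewise on $(W_i)_P$, with square zero. So it kills some nonzero homogeneous $f_i\in(W_i)_P$. Extend $D$ to $\Lambda'$. It kills the ratios of the coordinates of each $f_i$. By Lemma \ref{lem: generic}, $\Phi$ is separable algebraic over the field generated by these ratios, so $D(\Phi)=0$.

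Let $y_i$ be a nonzero coordinate of $f_i$. The degrees of the $y_i$ form a basis of $\Gamma/2\Gamma$. So every homogeneous element of $\Lambda'$ is the product of an element of $\Phi$, a monomial in the $y_i$, and a square. All three factors are killed by $D$.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop: criterion}
Suppose that $\ed(\bG;2)<n$. Then, for some odd $m$ and some $\chi\ne0$, there is a nonzero homogeneous $x\in(\fg_\chi)_P$ with $x^{[2]}=0$.
\begin{proof}
Put $L_m=F'((s_1))\cdots((s_r))$. The union of these fields over all odd $m$ is henselian. Its residue field $F'$ has no proper extension of odd degree, and its value group is divisible by all odd integers. So the union has no proper extension of odd degree either. By assumption, the torsor $Q$ over this union descends to a finitely generated field $L_0$ of transcendence degree less than $n$. Choose $m$ such that $L=L_m$ contains $L_0$ and the descent already holds over $L$.

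A separating transcendence basis of $F/k$, together with $s_1,\dots,s_r$, is a $2$-basis of both $S$ and $L$. In particular $[L:L^2]=2^n$, whereas $[L_0:L_0^2]<2^n$. So there is a field $L'$ with $L_0L^2\subset L'\subset L$ and $[L:L']=2$. Write $L=L'(y)$. Since $Q_L$ descends to $L'$, the derivation $d/dy$ of $L/L'$ extends to a nonzero $D\in\At(Q_L)$ with $D^2=0$.

Derivations of $S$ extend termwise to $L$. The common $2$-basis gives $\Der(L)=L\otimes_S\Der(S)$, and therefore $\At(Q_L)=L\otimes_S\At(Q)$. Write $D=\sum c_jD_j$ with $c_j\in L$, for a homogeneous basis $(D_j)$ of $\At(Q)$. Order $\Gamma$ lexicographically, as the valuation of $L$ does. Expanding the $c_j$, we find a nonzero homogeneous $D_\gamma\in\At(Q)$ of some degree $\gamma$ such that $D-D_\gamma$ only has terms of higher degree. The formula
\[ D^2=\sum_jc_j^2D_j^2+\sum_{i<j}c_ic_j[D_i,D_j]+\sum_{i,j}c_iD_i(c_j)D_j \]
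shows that the part of $D^2$ in degree $2\gamma$ is $D_\gamma^2$. Hence $D_\gamma^2=0$.

Now $D_\gamma$ lies in a single summand of \eqref{eq: decomposition}. By Lemma \ref{lem: M rigid}, this summand is not $\At(P)$.
\end{proof}
\end{proposition}

\section{The essential dimension of the groups of type $\mathsf{E}_7$ and $\mathsf{E}_8$}

We now exhibit admissible pairs and exclude the element $x$ of Proposition \ref{prop: criterion}. Until the final subsection, $k$ has characteristic $2$. For lower bounds we may and do assume that $k$ is algebraically closed.

\subsection{The simply connected group of type $\mathsf{E}_7$}

Let $\bM\subset\Esc$ be generated by the seven groups $\SL(V_u)$. The character group of its center $\bC$ is the weight lattice modulo the $2\epsilon_u$. This is the subspace of $\mathbb{F}_2^7$ spanned by the lines, that is, the Hamming code of dimension $4$ and minimum weight $3$. Choose a point $o\notin\ell_0$, let $\ell_i$ be the line through $o$ and $i\in\ell_0$, and put
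\[ W=A_{\ell_0}\oplus A_{\ell_1}\oplus A_{\ell_2}\oplus A_{\ell_3}. \]

\begin{lemma}\label{lem: E7 admissible}
The pair $(\bM,W)$ is admissible, with $r=4$, $d=8$ and $n=11$. Moreover, $q_0(v)\neq0$ for every line $\ell$ and every nonzero homogeneous $v\in(A_\ell)_P$.
\begin{proof}
A root $\sum_{u\notin\ell}\pm\epsilon_u$ restricts to $\bC$ as the complement of $\ell$, which is a nonzero codeword. This gives (\ref{ad1}). A weight that is nontrivial on $\bC$ has at least three nonzero coordinates. The size of its orbit under sign changes is then divisible by $8$, which gives (\ref{ad2}). The four chosen lines form a basis of the code, and we take the restrictions of $q_0$ as the $t_i$. This gives (\ref{ad3}), and (\ref{ad4}) is Lemma \ref{lem: app 7A1}. We have $n=32-21$.

Every $A_\ell$ is small and $q_0$ is nonzero on it. So the last claim follows from Lemma \ref{lem: generic}.
\end{proof}
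\end{lemma}

\begin{proposition}\label{prop: lower 11}
In characteristic $2$, we have $\ed(\Esc;2)\ge11$.
\begin{proof}
Suppose not, and take $x\in(\fg_\chi)_P$ as in Proposition \ref{prop: criterion}. The character $\chi$ is the complement of a line. Let $v\in(A_\ell)_P$ be homogeneous, for any line $\ell$. The weight spaces of $\bC$ in $A$ are the seven summands indexed by the lines, so $xv$ is a homogeneous element of the twist of one of them. Lemma \ref{lem: square zero isotropic}, applied over $\Lambda$, gives $q_0(xv)=0$. So $xv=0$ by Lemma \ref{lem: E7 admissible}. These $v$ span $A_P$ and the representation $A$ is faithful. Hence $x=0$, a contradiction.
\end{proof}
\end{proposition}

\subsection{The adjoint groups}

\begin{construction}\label{con: adjoint}
Let $\bG$ be $\Ead$ or $\mathsf{E}_8$. We choose a subgroup $\bM$ of maximal rank with center $\bC\cong\mu_2^2$, and write $\chi_1,\chi_2,\chi_3$ for the nontrivial characters of $\bC$.
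\begin{itemize}
\item For $\Ead$, let $\bM$ be the image of $\bN^\circ$. Then $\dim\bM=37$, and $\fg_{\chi_i}\cong V_j\otimes V_l\otimes O_i$ has dimension $d=32$. The normalizer of $\bM$ has component group $S_3$.
\item For $\mathsf{E}_8$, let $\bM=(\Spin_8\times\Spin_8)/\mu_2^2$ be the subgroup of type $2\mathsf{D}_4$. Then $\dim\bM=56$, and $\fg_{\chi_i}\cong O_i\otimes O_i$ has dimension $d=64$. The normalizer has component group $S_3\times\mathbb{Z}/2$, where $\mathbb{Z}/2$ exchanges the two factors and fixes each $\chi_i$.
\end{itemize}
In both cases $\fg_0$ is the Lie algebra of $\bM$, and $S_3$ permutes the $\chi_i$. Let $\bH$ be the stabilizer of $\chi_1$ in the normalizer of $\bM$. It acts on $W=\fg_{\chi_2}\oplus\fg_{\chi_3}$. The number $n=\dim W-\dim\bM$ equals $27$ for $\Ead$ and $72$ for $\mathsf{E}_8$.
\end{construction}

\begin{lemma}\label{lem: adjoint upper}
We have $\ed(\bG;2)\le\ed(\bH)\le n$.
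\begin{proof}
The Weyl group of $\bH$ has order $2^3\cdot192\cdot2=2^{10}\cdot3$ in the first case and $192^2\cdot4=2^{14}\cdot9$ in the second. So it contains a Sylow $2$-subgroup of the Weyl group of $\bG$. Every twisted form of $\bG$ has a maximal torus, so every $\bG$-torsor reduces to the normalizer of the split torus. After an extension of odd degree, it reduces to the preimage of the Sylow subgroup, and hence to $\bH$. The second inequality follows from \eqref{eq: free bound} and Lemma \ref{lem: app H}.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem: adjoint lower}
The pair $(\bM,W)$ is admissible and $\ed(\bG;2)\ge n$.
\begin{proof}
Condition (\ref{ad1}) was noted above, and (\ref{ad4}) is part of Lemma \ref{lem: app H}. Each $\fg_{\chi_i}$ is a tensor product of two orthogonal representations, whose polar forms are alternating. The product of these polar forms is the polar form of a unique quadratic form that vanishes on pure tensors. This gives (\ref{ad3}).

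For (\ref{ad2}), we count Weyl orbits of weights one simple factor at a time. An odd weight of $\mathsf{A}_1$ has an orbit of size $2$. A weight of $\mathsf{D}_4$ outside the root lattice has, up to triality, all coordinates in $\frac12+\mathbb{Z}$, so the $8$ even sign changes act freely on its orbit. Hence the orbit of any weight restricting to $\chi_i$ has size divisible by $d$.

If $\ed(\bG;2)<n$, take $x\in(\fg_\chi)_P$ as in Proposition \ref{prop: criterion}. The module $\fg_\chi$ is small, and the coordinates of the map $y\mapsto y^{[2]}$ are quadratic forms on it that vanish at $x$. By Lemma \ref{lem: generic}, they vanish identically. But for a root $\alpha$ occurring in $\fg_\chi$, we have $e_\alpha+e_{-\alpha}\in\fg_\chi$ and
\[ (e_\alpha+e_{-\alpha})^{[2]}=[e_\alpha,e_{-\alpha}]\ne0, \]
because some root pairs to $1$ with the coroot of $\alpha$. This is a contradiction.
\end{proof}
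\end{lemma}

\subsection{The main result}

\begin{theorem}\label{thm: main}
Consider the split groups over a field $k$. We have $\ed(\Esc)\le11$. If $k$ has characteristic $2$, then
\[ \ed(\Esc)=\ed(\Esc;2)=11,\qquad \ed(\Ead;2)=27,\qquad \ed(\mathsf{E}_8;2)=72. \]
\begin{proof}
For $\Esc$, combine Propositions \ref{prop: upper 11} and \ref{prop: lower 11}. For the other two groups, combine Lemmas \ref{lem: adjoint upper} and \ref{lem: adjoint lower}.
\end{proof}
\end{theorem}

\begin{remark}
In characteristic different from $2$, one has $\ed(\Esc;2)\ge11$ by \cite[Section 9]{EpD26}. So $\ed(\Esc)=11$ over every field. The proof of Theorem \ref{thm: main} does not use that preprint.
\end{remark}

\appendix

\section{Generic stabilizers}\label{app}

Here $k$ is algebraically closed. Stabilizers are group schemes. We compute with their points over arbitrary $k$-algebras, which we lift to the simply connected cover after a faithfully flat extension. The set of vectors with trivial stabilizer is constructible, so it is enough to prove that it is dense.

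One observation will be used repeatedly. Suppose that a component of the group carries a summand $W_i$ of the representation to a different summand $W_j$, and that the identity component has a nonconstant invariant $\phi$ on $W_j$. Then $\phi(hw_i)$ is the same for all $h$ in that component, and it differs from $\phi(w_j)$ for general $w$. So this component does not meet the stabilizer of a general vector.

\subsection{The simply connected case}

\begin{lemma}\label{lem: app N}
In every characteristic, $A'=\bigoplus V_i\otimes O_i$ is a generically free $\bN$-module.
\begin{proof}
View a general vector as three injective maps $w_i:V_i^*\to O_i$ with nondegenerate images. The Gram determinants of the $w_i$ are nonconstant invariants of $\bN^\circ$, so the stabilizer lies in $\bN^\circ$. Let $(g_1,g_2,g_3,s)$ be a point of it. It suffices to show that $s\in\Spin_8$ is central. Indeed, $g_i$ is then the scalar by which $s$ acts on $O_i$. These three scalars have product $1$, so the element acts trivially on $A$.

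The element $s$ preserves the image of $w_1$. The stabilizer of this plane has two components, and its identity component $\bL'$ is a Levi subgroup of type $\mathsf{A}_3$. Under $\bL'$ we have
\[ O_2=U\oplus U^*,\qquad O_3=U'\oplus U'^*, \]
where $\dim U=4$ and $U'$ is the twist of $U$ by a character. Moreover, $s$ fixes the bivectors $\wedge^2w_2$ and $\wedge^2w_3$. Their components in $U\otimes U^*$ and $U'\otimes U'^*$ are two independent general endomorphisms $a,b\in\End(U)$ of rank $2$. They have the following two open properties, as the examples in terms of matrix units show.
\begin{itemize}
\item They generate $\End(U)$. Take $a=E_{21}+E_{32}$ and $b=E_{43}+E_{14}$, for which $b^2a^2=E_{11}$.
\item We have $\tr(a^2b^2ab)\ne\tr(bab^2a^2)$. Take $a=E_{21}+E_{32}$ and $b=E_{13}+E_{32}$, for which the traces are $1$ and $0$.
\end{itemize}

A $k$-point $s$ outside $\bL'$ exchanges $U$ with $U^*$ and $U'$ with $U'^*$. By Schur's lemma, the resulting maps $U\to U^*$ and $U'\to U'^*$ are proportional. So $s$ sends $(a,b)$ to $(-a^\dagger,-b^\dagger)$ for a single anti-automorphism $\dagger$ of $\End(U)$. By the second property, $s$ cannot fix $(a,b)$.

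Hence $s$ lies in $\bL'$. By the first property, it acts on $U$ by a scalar $z$. The component of $\wedge^2w_2$ in $\wedge^2U$ is nonzero, so $z^2=1$. Thus $s$ is a scalar on $O_2$, and it is central.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem: app 7A1}
The subgroup $\bM\subset\Esc$ of type $7\mathsf{A}_1$ acts generically freely on $A_{\ell_0}\oplus\dots\oplus A_{\ell_3}$.
\begin{proof}
As in the proof of Lemma \ref{lem: birational}, a general $x\in A_\ell$ is conjugate under $\SL_2^3$ to a sum of two vectors of opposite weights. For such a sum, the Lie algebra of $\SL_2^3$ maps onto a subspace of dimension $7$. So the stabilizer of $x$ is smooth, and its identity component is the torus given by $cc'c''=1$, where $c,c',c''$ are the coordinates of the diagonal torus. Any other element of the stabilizer normalizes this torus, so it exchanges the two coordinate lines in all three factors. In particular, $x$ marks a pair of points in $\mathbb{P}(V_u)$ for each $u\in\ell$.

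Let $(g_u)$ fix a general vector. Its four components can be moved independently, so all marked pairs are in general position. The element $g_o$ preserves three general pairs and is therefore scalar. Write $\ell_i=\{o,i,i'\}$. It follows that $(g_o,g_i,g_{i'})$ lies in the torus above. So $g_i$ fixes both points marked by $\ell_i$. It also preserves the pair marked by $\ell_0$, hence it is scalar. The relation $cc'c''=1$ now makes $g_{i'}$ scalar. So the element lies in $\bC$, and it is trivial because the four lines generate $\widehat\bC$.
\end{proof}
\end{lemma}

\subsection{The adjoint cases}

From here on, $k$ has characteristic $2$.

\begin{lemma}\label{lem: pencil}
Let $\varphi$ be a nondegenerate quadratic form of dimension $2e$. The stabilizer in $\mathbf{O}(\varphi)$ of a general quadratic form $\psi$ preserves each plane of an orthogonal decomposition into hyperbolic planes. It equals $(\mu_2\times\mathbb{Z}/2)^e\subset\mathbf{O}_2^e$, where each $\mathbb{Z}/2$ is generated by a reflection.
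\begin{proof}
The polar form of $\psi$ is obtained from that of $\varphi$ by a self-adjoint operator. The characteristic polynomial of this operator is the square of a Pfaffian, which has distinct roots $\lambda_1,\dots,\lambda_e$ for general $\psi$. The generalized eigenspaces are planes, orthogonal for both forms and preserved by the stabilizer.

On the $j$-th plane, take coordinates with $\varphi=xy$. Then $\psi=\lambda_jxy+\alpha x^2+\beta y^2$. Adding the square of a linear form to $\psi$ does not change its polar form, so $\alpha\beta\ne0$ in general. The stabilizer of this binary form in $\mathbf{O}_2=\Gm\rtimes\mathbb{Z}/2$ is $\mu_2\times\mathbb{Z}/2$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem: conjugates}
Let $\mathbf{S}$ and $\mathbf{S}'$ be finite subgroup schemes of an adjoint semisimple group, with identity components of multiplicative type. Then $\mathbf{S}\cap g\mathbf{S}'g^{-1}=1$ for general $g$.
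\begin{proof}
Both groups have only finitely many subgroups of prime order, and a nontrivial intersection contains one of them. The $g$ that carry one given subgroup of prime order to another form the empty set or a coset of a normalizer. This normalizer is proper, since a normal subgroup that is \'etale or of multiplicative type is central.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem: app H}
In both cases of Construction \ref{con: adjoint}, $W$ is a generically free $\bH$-module.
\begin{proof}
Let $(w_2,w_3)$ be a general vector. Both summands carry invariant quadratic forms, so we can ignore the components of $\bH$ that exchange them.

Consider $\Ead$ first. We view the two components as injective maps $w_2:V_1\otimes V_3\to O_2$ and $w_3:V_1\otimes V_2\to O_3$. Let $(g_1,g_2,g_3,s)$ fix them. Then $(g_1,g_3)$ preserves the pullback along $w_2$ of the quadratic form on $O_2$, which is a general quadratic form on $V_1\otimes V_3$. By Lemma \ref{lem: pencil}, its stabilizer in $\mathbf{SO}_4$ is generated by the $2$-torsion of a maximal torus and an element inverting that torus. This finite group meets $\SL(V_3)$ only in its center. The same holds for $(g_1,g_2)$.

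So the image of $g_1$ in $\mathbf{PGL}(V_1)$ lies in two finite subgroups. Moving $w_3$ by $\SL(V_1)$ and applying Lemma \ref{lem: conjugates}, we find that $g_1$ is central. Then $g_2$ and $g_3$ are central too. Up to a central factor, $s$ now fixes general $4$-dimensional subspaces of $O_2$ and $O_3$ pointwise. Their products under the octonion multiplication $O_2\times O_3\to O_1$ span $O_1$. Indeed, this is an open condition, and it holds when the first subspace is a quaternion subalgebra and the second contains $1$ and an invertible element orthogonal to that subalgebra. So $s$ is central. The element therefore lies in $\bC$, and it is trivial because $\chi_2$ and $\chi_3$ generate $\widehat\bC$.

Now consider $\mathsf{E}_8$. We view $w_i$ as a bijection $O_i\to O_i$, on which $(s',s)\in\Spin_8\times\Spin_8$ acts by $w_i\mapsto sw_is'^{-1}$. If $(s',s)$ fixes both maps, then $s'$ preserves a general quadratic form on $O_2$ and one on $O_3$. By Lemmas \ref{lem: pencil} and \ref{lem: conjugates}, $s'$ is central. Modulo the diagonal $\mu_2^2$ we may take $s'=1$. Then $s$ is trivial on $O_2\oplus O_3$, so $s=1$.

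It remains to treat the component of $\bH$ that exchanges the two factors and preserves both summands. If $h$ in this component fixes a general vector, then $h^2=1$ by the previous paragraph. Identify the two factors by means of $h$. The involutions in the component are the elements $(s,s^{-1})h$, so they form a family of dimension $28$. By Schur's lemma, each of them acts on $O_i\otimes O_i$ as a flip, with fixed space of dimension $36$. So the vectors fixed by one of these involutions form a set of dimension at most $28+2\cdot36<128$.
\end{proof}
\end{lemma}

\begin{thebibliography}{GPR23}

\bibitem[Bae26]{Bae26} S.~Baek. Essential dimension of simple algebras in characteristic $p$. Preprint, arXiv:2612.02046, 2026.

\bibitem[BC15]{BC15} A.~Babic and V.~Chernousov. Lower bounds for essential dimensions in characteristic 2 via orthogonal representations. \emph{Pacific J. Math.}, 279, 2015.

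\bibitem[BF03]{BF03} G.~Berhuy and G.~Favi. Essential dimension: a functorial point of view (after A.~Merkurjev). \emph{Doc. Math.}, 8, 2003.

\bibitem[BR97]{BR97} J.~Buhler and Z.~Reichstein. On the essential dimension of a finite group. \emph{Compositio Math.}, 106, 1997.

\bibitem[Bro69]{Bro69} R.~B. Brown. Groups of type $E_7$. \emph{J. Reine Angew. Math.}, 236, 1969.

\bibitem[BRV10]{BRV10} P.~Brosnan, Z.~Reichstein, and A.~Vistoli. Essential dimension, spinor groups, and quadratic forms. \emph{Ann. of Math. (2)}, 171, 2010.

\bibitem[EpD26]{EpD26} \emph{Essential $p$-dimension of split simple algebraic groups}. Preprint, arXiv:2612.07539, 2026.

\bibitem[GG16]{GG16} S.~Garibaldi and R.~M. Guralnick. Essential dimension of algebraic groups, including bad characteristic. \emph{Arch. Math.}, 107, 2016.

\bibitem[GPR23]{GPR23} S.~Garibaldi, H.~P. Petersson, and M.~L. Racine. Albert algebras over $\mathbb{Z}$ and other rings. \emph{Forum Math. Sigma}, 11, 2023.

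\bibitem[GR09]{GR09} P.~Gille and Z.~Reichstein. A lower bound on the essential dimension of a connected linear group. \emph{Comment. Math. Helv.}, 84, 2009.

\bibitem[KM08]{KM08} N.~A. Karpenko and A.~S. Merkurjev. Essential dimension of finite $p$-groups. \emph{Invent. Math.}, 172, 2008.

\bibitem[LM17]{LM17} R.~L\"otscher and M.~MacDonald. The slice method for $G$-torsors. \emph{Adv. Math.}, 320, 2017.

\bibitem[Mac13]{Mac13} M.~L. MacDonald. Upper bounds for the essential dimension of $E_7$. \emph{Canad. Math. Bull.}, 56, 2013.

\bibitem[Man06]{Man06} L.~Manivel. Configurations of lines and models of Lie algebras. \emph{J. Algebra}, 304, 2006.

\bibitem[Mer96]{Mer96} A.~S. Merkurjev. Maximal indexes of Tits algebras. \emph{Doc. Math.}, 1, 1996.

\bibitem[Mer13]{Mer13} A.~S. Merkurjev. Essential dimension: a survey. \emph{Transform. Groups}, 18, 2013.

\bibitem[Ofe24]{Ofe24} D.~Ofek. Lower bounds on the essential dimension of reductive groups. Preprint, arXiv:2411.03789, 2024.

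\bibitem[Rei00]{Rei00} Z.~Reichstein. On the notion of essential dimension for algebraic groups. \emph{Transform. Groups}, 5, 2000.

\bibitem[RY00]{RY00} Z.~Reichstein and B.~Youssin. Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties. \emph{Canad. J. Math.}, 52, 2000.

\bibitem[Sme25]{Sme25} M.~Smet. Hermitian cubic norm structures and groups of relative rank one. Preprint, arXiv:2506.14509, 2025.

\bibitem[Tot19]{Tot19} B.~Totaro. Essential dimension of the spin groups in characteristic 2. \emph{Comment. Math. Helv.}, 94, 2019.

\end{thebibliography}

\end{document}
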